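\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\fm{\mathfrak{m}}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Circle homeomorphisms with breaks]{Circle homeomorphisms with breaks and the Hooper-Thurston-Veech construction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a circle homeomorphism such that $\log f'$ has bounded variation and at least one jump. We prove that $f+t$ has rational rotation number for almost every $t$. It follows that almost every piecewise linear circle homeomorphism is Morse-Smale. We also prove the genus one case of Ghazouani's conjecture on dilation surfaces. Exceptional parameters are produced by the Hooper-Thurston-Veech construction with a non-constant harmonic function. In this way we show that every quadratic irrational is the rotation number of a piecewise linear homeomorphism defined over $\Q$.
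\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be an orientation-preserving homeomorphism of $\T=\R/\Z$ and let
$$
E(f):=\{t\in\R:\ f+t \text{ has irrational rotation number}\}.
$$
If $f$ is a smooth diffeomorphism, $E(f)$ has positive Lebesgue measure~\cite{Her77}. For critical circle maps it has measure zero~\cite{Swi88}. We are interested in maps with \emph{breaks}, that is, jumps of $\log f'$. To our knowledge, irrational rotation numbers have been shown to be exceptional in two such situations:
\begin{enumerate}
\item Piecewise smooth maps with one break, by Khanin and Vul~\cite{KV91}, or with several breaks whose jumps have non-zero sum, by Khmelev~\cite{Khm05}. For a piecewise linear (PL) map this sum is always zero.
\item PL maps with exactly two breaks, by Ghazouani~\cite{Gha21}.
\end{enumerate}
PL homeomorphisms are the return maps of straight line foliations on dilation tori. Liousse~\cite{Lio95} showed that Morse-Smale dynamics is topologically generic for transversely affine foliations. Ghazouani~\cite{Gha19} conjectured that on every closed dilation surface which is not a translation surface, almost every direction is Morse-Smale.

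Our main result puts no condition on the number of breaks or on their sizes. It concerns Herman's \emph{class P}, which consists of the Lipschitz homeomorphisms for which $\log f'$ has bounded variation.

\begin{theorem}\label{THM:Main}
If $f$ is of class P and has at least one break, then $E(f)$ has Lebesgue measure zero.
\end{theorem}

We call a PL homeomorphism \emph{Morse-Smale} if it has periodic orbits and all of them avoid the breaks and have multiplier different from $1$. The same term is used for foliations on dilation tori, with closed leaves and singular points in place of periodic orbits and breaks. PL homeomorphisms with $d$ breaks are parametrized by the breaks and their images, and this defines a Lebesgue measure on them.

\begin{corollary}\label{COR:PL}
For every $d\geq2$, almost every PL circle homeomorphism with $d$ breaks is Morse-Smale.
\end{corollary}

The proof of Theorem~\ref{THM:Main} allows the breaks to move with the parameter. This gives Ghazouani's conjecture in genus one.\footnote{A dilation torus without singular points is a translation torus or a Hopf torus. On the latter every direction is Morse-Smale.}

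\begin{theorem}\label{THM:Tori}
On a dilation torus with at least one singular point, the foliation in almost every direction is Morse-Smale.
\end{theorem}

A second problem is to decide which irrational numbers do occur. Say that a PL homeomorphism is \emph{defined over $\Q$} if its breaks and the coefficients of its affine pieces are rational. Elements of Thompson's group $T$ have rational rotation number~\cite{GS87}, while Boshernitzan~\cite{Bos93} found maps defined over $\Q$ whose rotation number is a transcendental ratio of logarithms. Calegari~\cite{Cal07} asked whether algebraic irrationals are excluded. Belk, Hyde and Moore~\cite{BHM22} showed that they are not, by exhibiting a map with rotation number $\sqrt2-1$. Their example raises the question of which quadratic irrationals arise.

\begin{theorem}\label{THM:Quadratic}
Every real quadratic irrational is, modulo $1$, the rotation number of a PL circle homeomorphism defined over $\Q$.
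\end{theorem}

The same construction shows that Theorem~\ref{THM:Main} cannot be improved to a uniform bound on dimension.

\begin{theorem}\label{THM:Dimension}
There are PL homeomorphisms $f$ with two breaks for which the Hausdorff dimension of $E(f)$ is arbitrarily close to $1$.
\end{theorem}

\emph{About the proofs}. Theorems~\ref{THM:Quadratic} and~\ref{THM:Dimension} use the Hooper-Thurston-Veech construction of Morales and Valdez~\cite{MV20}, which builds on Hooper's work~\cite{Hoo15}. It turns a positive harmonic function on an infinite graph into a flat surface with two affine multitwists. Such a function need not be unique, so one mapping class can be affine for many flat structures, with different derivatives~\cite[Theorem 1.7]{MV20}. On the infinite staircase, an exponential harmonic function yields a family of PL maps and the constant one yields the rotations. The rotation number is the map which compares directions in the two structures. We prove Theorem~\ref{THM:Quadratic} by choosing the exponential so that a product of multitwists has a rational eigendirection.

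A general $f$ has no such symmetries, and the proof of Theorem~\ref{THM:Main} does not use multitwists. It compares two transverse measures, Lebesgue measure and the invariant one. The rotation number is monotone in $t$, hence differentiable almost everywhere. We deduce from this, for an arbitrary homeomorphism $f$, that the invariant measure has an $L^2$ density for almost every $t\in E(f)$. A density forces each jump of $\log f'$ to be compensated at small scales by other variation of $\log f'$ near its orbit. A transversality estimate shows that this happens only for a null set of parameters.

\begin{remark}
The first of these steps is modelled on Kotani theory for $\mathrm{SL}(2,\R)$-cocycles, see~\cite{DS83} and~\cite{AK15}. The second is the usual way to prove that invariant measures of maps with breaks are singular, see~\cite{Her79}, \cite{DK98} and~\cite{Lio05}. Parameter estimates of the kind used in the third appear in~\cite{Swi88}. Boulanger, Fougeron and Ghazouani~\cite{BFG20} used the limit set of a Veech group to describe the exceptional directions of a dilation surface of genus two, as we do for Theorem~\ref{THM:Dimension}.
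\end{remark}

Our arguments need a monotone rotation number, and they leave Ghazouani's conjecture open in higher genus. The following would be a first step.

\begin{question}
On a closed dilation surface of genus at least two, is it true for almost every direction that all non-atomic transverse invariant measures are absolutely continuous?
\end{question}

\emph{Outline}. Section~\ref{Sec:Prelim} collects the classical facts that we use. Section~\ref{Sec:HTV} treats the staircase and contains the proofs of Theorems~\ref{THM:Quadratic} and~\ref{THM:Dimension}. Theorem~\ref{THM:Main}, Corollary~\ref{COR:PL} and Theorem~\ref{THM:Tori} are proved in Section~\ref{Sec:Proofs}.

\section{Preliminaries}\label{Sec:Prelim}

\subsection{Rotation numbers}
We refer to~\cite{Her79} for circle maps. A lift of $f$ to $\R$ is denoted by $F$, and $\rho(F):=\lim (F^n(x)-x)/n$. This number is continuous and non-decreasing in $F$. It equals $\int(F(x)-x)\,d\mu$ for every invariant probability measure $\mu$. We identify measures on $\T$ with periodic measures on $\R$, and write $|X|$ for the Lebesgue measure of $X$.

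If $\rho=\rho(F)$ is irrational, then $\mu$ is unique and has no atoms. Its primitive $H(x):=\int_0^x d\mu$ satisfies
$$
H(x+1)=H(x)+1,\qquad H\circ F=H+\rho.
$$

\begin{definition}
A \emph{monotone family} is a family of lifts $F_t$ of circle homeomorphisms, indexed by a compact interval $J$ and continuous in $(t,x)$, such that $F_t-F_s\geq c(t-s)$ for some $c>0$ and all $s<t$.
\end{definition}

After rescaling the parameter we always assume $c=1$. We write $\rho(t):=\rho(F_t)$ and $E:=\{t\in J:\rho(t)\notin\Q\}$. For $t\in E$ we denote by $\mu_t$ the invariant measure and by $H_t$ its primitive. By uniqueness, $t\mapsto\mu_t$ is weakly continuous on $E$.

\subsection{Continued fractions}
Let $q_1<q_2<\cdots$ be the denominators of the convergents of an irrational $\rho$. Put $\Delta_n:=\|q_n\rho\|$, where $\|\cdot\|$ is the distance to $\Z$. Then
\begin{equation}\label{EQ:CF}
q_{n+2}\geq2q_n,\qquad \Delta_n>2\Delta_{n+2},\qquad \Delta_n>\frac1{2q_{n+1}},\qquad \|k\rho\|\geq\Delta_n\ \text{ if }0<|k|<q_{n+1}.
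\end{equation}
By a theorem of Khinchin, for almost every $\rho$ there is $B>0$ such that $q_n\leq2^{Bn}$ for all $n$. See~\cite{Khi64} for these facts.

\subsection{Homeomorphisms of class P}
For $f$ of class P, let $\varphi$ be the right-continuous function of bounded variation which equals $\log f'$ almost everywhere. Let $|d\varphi|$ be its variation measure on $\T$, and let $V$ be an upper bound for its mass. The breaks of $f$ are the atoms of $|d\varphi|$.

If $I,F(I),\ldots,F^{k-1}(I)$ project to arcs with disjoint interiors, then $\log (F^k)'$ oscillates by at most $V$ on $I$. Hence for every interval $I'\subset I$,
\begin{equation}\label{EQ:Distortion}
\frac{|F^k(I')|}{|F^k(I)|}\geq e^{-V}\frac{|I'|}{|I|}.
\end{equation}

\begin{theorem}[Denjoy, see {\cite[Chapter VI]{Her79}}]\label{THM:Denjoy}
If $f$ is of class P with irrational rotation number, then $H$ is a homeomorphism, and $F^{q_n}$ and $F^{-q_n}$ are $e^V$-Lipschitz for every $n$.
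\end{theorem}

Let $I_n(x)$ be the interval with left endpoint $x$ and $\mu$-measure $\Delta_n$, so that $F(I_n(x))=I_n(F(x))$. By~\eqref{EQ:CF}, $I_n(x)$ contains both $I_{n+2}(x)$ and the adjacent interval of the same $\mu$-measure. The latter is the image of the former under $f^{q_{n+2}}$ or its inverse. Theorem~\ref{THM:Denjoy} therefore gives
\begin{equation}\label{EQ:Shrinking}
|I_{n+2l}(x)|\leq\kappa^l\,|I_n(x)|,\qquad \kappa:=(1+e^{-V})^{-1}<1.
\end{equation}
The same holds for intervals with right endpoint $x$.

\subsection{Dilation tori}
A \emph{dilation torus} is a torus obtained from finitely many Euclidean polygons by gluing their sides with maps $z\mapsto az+b$, $a>0$. By the Gauss-Bonnet formula, the angle at each vertex is $2\pi$. A vertex is \emph{singular} if the product of the factors $a$ around it, its \emph{holonomy}, is not $1$. Each direction defines an oriented topological foliation of the whole torus by straight lines.

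\section{The Hooper-Thurston-Veech construction on the staircase}\label{Sec:HTV}

We recall the surfaces used in the proof of~\cite[Theorem 1.7]{MV20}. Consider the graph with vertex set $\Z$ and edges $\{n,n+1\}$. For $r\geq1$, the function $\mathbf h(n)=r^n$ is $\lambda$-harmonic with $\lambda=r+r^{-1}$, that is,
$$
\mathbf h(n-1)+\mathbf h(n+1)=\lambda\mathbf h(n).
$$
To each edge $\{i,j\}$, with $i$ even and $j$ odd, assign a rectangle $R_{i,j}$ of height $\mathbf h(i)$ and width $\mathbf h(j)$. Glue $R_{i,i-1}$ and $R_{i,i+1}$ into a horizontal cylinder, and $R_{j-1,j}$ and $R_{j+1,j}$ into a vertical one. With the corners removed, the result is a translation surface $M_\lambda$ of infinite type.

By harmonicity all these cylinders have modulus $1/\lambda$. Hence the multitwists $T_\alpha$ and $T_\beta$ along the horizontal and vertical core curves are affine, with
$$
DT_\alpha=\begin{pmatrix}1&\lambda\\0&1\end{pmatrix},\qquad DT_\beta^{-1}=\begin{pmatrix}1&0\\\lambda&1\end{pmatrix}.
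$$

\noindent\textbf{The quotient torus}. The shift $n\mapsto n+2$ acts on $M_\lambda$ as a dilation of ratio $r^2$ and commutes with both multitwists. The quotient, with the corners filled in, is a dilation torus $X_r$. It consists of the cylinder $R_{0,1}\cup R_{0,-1}$, of height $1$ and circumference $\lambda$, with the top of each rectangle glued to the bottom of the other one.

Rescale the boundary circles to have length $1$ and put $a=r^2/(1+r^2)$. The gluing map $g_r$ has the lift $G_r$ which sends $[0,a]$ affinely onto $[a,1]$, and $[a,1]$ affinely onto $[1,1+a]$. Its slopes are $r^{\pm2}$, and $G_r^2(x)=x+1$. The foliation in the direction $(\lambda t,1)$ has return map $g_r+t$ on the top of the cylinder. Define
$$
\xi(t):=\rho(G_r+t)-\tfrac12,\qquad \xi(\infty):=\infty.
$$
This is a continuous monotone self-map of $\R\cup\{\infty\}$ with $\xi(0)=0$. For the constant harmonic function, that is for $r=1$ and $\lambda=2$, it is the identity.

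\begin{lemma}\label{LEM:Equivariance}
For all $r\geq1$ and all $t$,
$$
\xi(t+1)=\xi(t)+1\qquad\text{and}\qquad \xi\Big(\frac{t}{1+\lambda^2t}\Big)=\frac{\xi(t)}{1+4\xi(t)}.
$$
\end{lemma}

\begin{proof}
The first identity is clear. The horizontal core curves project to one simple closed curve in $X_r$, and so do the vertical ones. Let $[\alpha]$ and $[\beta]$ be the homology classes of these two curves, oriented rightwards and upwards. The vertical curve crosses the horizontal cylinder twice, and it is a leaf for $t=0$. Hence a leaf with parameter $t$ has asymptotic class $\xi(t)[\alpha]+\frac12[\beta]$ per crossing of that cylinder.

The map $T_\beta^{-1}$ descends to a Dehn twist of $X_r$, which fixes $[\beta]$ and sends $[\alpha]$ to $[\alpha]+2[\beta]$. So it sends the class above to $\xi(t)[\alpha]+\frac12(1+4\xi(t))[\beta]$. Being affine, it also sends the foliation in the direction $(\lambda t,1)$ to the one in the direction $(\lambda t,1+\lambda^2t)$. Comparing the lines spanned by the asymptotic classes gives the second identity.
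\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM:Quadratic}]
For an integer $n\geq1$ choose
$$
r^2=\frac{2n+1}{2n},\qquad t=n+\frac{n}{4n+1}.
$$
Then $F:=G_r+t$ is defined over $\Q$. We have $\lambda^2=(4n+1)^2/(2n(2n+1))$, and so $\lambda^2t(t-n)=n$. Equivalently,
$$
t=n+\frac{t}{1+\lambda^2t},
$$
which says that $(\lambda t,1)$ is an eigendirection of $T_\alpha^nT_\beta^{-1}$. By Lemma~\ref{LEM:Equivariance}, the number $\xi=\xi(t)\geq0$ satisfies $\xi=n+\xi/(1+4\xi)$, that is, $4\xi(\xi-n)=n$. Therefore
$$
\rho(F)=\frac{n+1+\sqrt{n(n+1)}}{2}.
$$

Let $D>1$ be squarefree. Pell's equation $x^2-4Dy^2=1$ has a solution in positive integers, and $x$ is odd. Writing $x=2n+1$ we get $n(n+1)=Dy^2$. For this $n$, every irrational element of $\Q(\sqrt D)$ has the form $(k\rho(F)+l)/N$ with $k,l\in\Z$ and $N\geq1$. This number is the value of $\rho$ at the lift $x\mapsto(F^k(Nx)+l)/N$, which is PL and defined over $\Q$.
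\end{proof}

\begin{remark}
For $n=1$ the slopes are $2/3$ and $3/2$ and the field is $\Q(\sqrt2)$, as in~\cite{BHM22}.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{THM:Dimension}]
Let $\Gamma_\lambda$ be the non-elementary Fuchsian group generated by $t\mapsto t+1$ and $t\mapsto t/(1+\lambda^2t)$. The set of points at which $\xi$ is not locally constant is closed and non-empty. It is $\Gamma_\lambda$-invariant by Lemma~\ref{LEM:Equivariance}, so it contains the limit set $\Lambda_\lambda$. Since $\xi$ is monotone, it takes rational values at only countably many points of this set. Thus $\dim E(g_r)\geq\dim\Lambda_\lambda$.

As $r\to1$, the groups $\Gamma_\lambda$ converge algebraically to the lattice $\Gamma_2$. The Hausdorff dimension of the limit set of a finitely generated Kleinian group is lower semicontinuous under algebraic convergence~\cite{BJ97}. Hence $\dim\Lambda_\lambda\to1$.
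\end{proof}

\begin{remark}
Morales and Valdez observe that $T_\alpha T_\beta$ is parabolic for $\lambda=2$ and hyperbolic for $\lambda>2$. In the second case its fixed parameters are $1-a$ and $a$. By Lemma~\ref{LEM:Equivariance}, $\xi$ sends both to the parabolic fixed point $1/2$. So the rotation number is constant on $[1-a,a]$ and on all its images under $\Gamma_\lambda$. This is the mechanism behind Theorem~\ref{THM:Main} for the maps $g_r$.
\end{remark}

\section{Proof of results}\label{Sec:Proofs}

The remaining results follow from a statement about monotone families.

\begin{theorem}\label{THM:Families}
Let $(F_t)_{t\in J}$ be a monotone family of maps of class P, and $\varphi_t=\log F_t'$. Suppose that there are a constant $V$, Lipschitz functions $b_1,\ldots,b_d:J\to\R$ and a finite measure $\fm$ on $\T$ such that:
\begin{enumerate}
\item $|d\varphi_t|$ has mass at most $V$ for all $t$,
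\item $|d\varphi_t|$ is absolutely continuous with respect to $\fm_t:=\fm+\sum_i\delta_{b_i(t)}$ for all $t$, and
\item for almost every $t$, the point $b_1(t)$ is a break of $f_t$ and no other point of its orbit is a break.
\end{enumerate}
Then $|E|=0$.
\end{theorem}

Some hypothesis like (3) is needed, as one sees by conjugating the rotations by a fixed PL map.

\subsection{Proof of Theorem~\ref{THM:Families}}
We carry out the three steps described in the introduction and then combine them.

\medskip
\noindent\emph{Invariant densities}. This step needs no regularity of the maps.

\begin{proposition}\label{PROP:Density}
In any monotone family, for almost every $t\in E$ we have $\rho'(t)>0$ and $\mu_t$ has a density in $L^2(\T)$.
\end{proposition}

\begin{proof}
Let $s<t$ be in $E$. Since $H_s-\mathrm{id}$ is periodic and $\mu_t$ is invariant,
$$
\rho(t)=\int\big(H_s(F_t(x))-H_s(x)\big)\,d\mu_t(x)=\rho(s)+\int\mu_s\big([F_s(x),F_t(x)]\big)\,d\mu_t(x).
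$$
Using $F_s\leq F_t-(t-s)$ and the invariance of $\mu_t$ again, we get
\begin{equation}\label{EQ:Intersection}
\int\mu_s\big([x-(t-s),x]\big)\,d\mu_t(x)\leq\rho(t)-\rho(s).
\end{equation}

Let $t_0\in E$ be a density point of $E$ at which $\rho$ has a finite derivative. Almost every point of $E$ is of this kind. For small $\varepsilon>0$ put $J_\varepsilon=[t_0-\varepsilon,t_0+\varepsilon]$ and $E_\varepsilon=E\cap J_\varepsilon$. For $\gamma\in[\frac13,\frac23]$, let $\nu_\gamma$ be the average over $t\in E_\varepsilon$ of the images of $\mu_t$ under $x\mapsto x-\gamma(t-t_0)$. Define
$$
N_\delta(\nu):=\frac1{2\delta}\,(\nu\times\nu)\{(x,y):\|x-y\|\leq\delta\}.
$$
By Fubini's theorem, $\int_{1/3}^{2/3}N_\delta(\nu_\gamma)\,d\gamma$ is the average over $(s,t)\in E_\varepsilon^2$ of
$$
K_\delta(s,t):=\frac1{2\delta}\iint\Big|\big\{\gamma\in[\tfrac13,\tfrac23]:\|x-y-\gamma(t-s)\|\leq\delta\big\}\Big|\,d\mu_t(x)\,d\mu_s(y).
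$$

If $t-s\geq3\delta$, the set of $\gamma$ in this formula has measure at most $2\delta/(t-s)$, and it is empty unless $y\in[x-(t-s),x]$. So~\eqref{EQ:Intersection} gives
$$
K_\delta(s,t)=K_\delta(t,s)\leq\frac{\rho(t)-\rho(s)}{t-s}.
$$
For all pairs we have $K_\delta(s,t)\leq w_s(\delta)/(6\delta)$, where $w_s(\delta)$ is the largest $\mu_s$-measure of an arc of length $2\delta$. Thus the integral of $K_\delta$ over $|t-s|<3\delta$ is at most $\int_{E_\varepsilon}w_s(\delta)\,ds$. This tends to $0$ with $\delta$, because the measures $\mu_s$ have no atoms. Finally,
$$
\iint_{\substack{s,t\in J_\varepsilon\\ s<t}}\frac{\rho(t)-\rho(s)}{t-s}\,ds\,dt
=\int_{J_\varepsilon}\Bigg(\iint_{\substack{s,t\in J_\varepsilon\\ s<v<t}}\frac{ds\,dt}{t-s}\Bigg)d\rho(v)\leq2\varepsilon\int_{J_\varepsilon}d\rho.
$$
We conclude that
$$
\limsup_{\delta\to0}\int_{1/3}^{2/3}N_\delta(\nu_\gamma)\,d\gamma\leq Q_\varepsilon:=\frac{4\varepsilon\big(\rho(t_0+\varepsilon)-\rho(t_0-\varepsilon)\big)}{|E_\varepsilon|^2}.
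$$

By Fatou's lemma, $\liminf_{\delta\to0}N_\delta(\nu_\gamma)\leq3Q_\varepsilon$ for some $\gamma=\gamma(\varepsilon)$. The convolution of $\nu_\gamma$ with the uniform probability on $[0,\delta]$ has squared $L^2$ norm at most $2N_\delta(\nu_\gamma)$. By weak compactness, $\nu_\gamma$ has a density of squared norm at most $6Q_\varepsilon$.

As $\varepsilon\to0$ we have $Q_\varepsilon\to2\rho'(t_0)$, and $\nu_{\gamma(\varepsilon)}$ converges weakly to $\mu_{t_0}$. Hence $\mu_{t_0}$ has a density $u$, and $1\leq\int u^2\leq12\rho'(t_0)$.
\end{proof}

\noindent\emph{Compensation of a jump}. Fix a map $f$ of class P with irrational rotation number $\rho$, and a break $b$ at which $\varphi$ jumps by $a\neq0$. Let $\nu$ be the restriction of $|d\varphi|$ to $\T\setminus\{b\}$. For $N,L\geq1$ define
\begin{equation}\label{EQ:U}
U(N,L):=\big\{x\in\T:\ \|H(b)+k\rho-H(x)\|\leq\Delta_{N+L}\text{ for some }|k|<q_N\big\}.
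\end{equation}

\begin{lemma}\label{LEM:Jump}
Suppose that $\mu$ is absolutely continuous, and fix $L,A\geq1$. Then $\nu(U(N,L))\geq|a|/2$ for all sufficiently large $N$ with $q_{N+L+1}\leq Aq_N$.
\end{lemma}

\begin{proof}
The density $u$ of $\mu$ satisfies $(u\circ f)f'=u$ almost everywhere, and $0<u<\infty$ holds $\mu$-almost everywhere. Since $H$ sends $\mu$ to Lebesgue measure, $\psi:=\log u\circ H^{-1}$ is finite almost everywhere, and for almost every $y$,
$$
S_N(y):=\sum_{i=0}^{q_N-1}\varphi\circ H^{-1}(y+i\rho)=\psi(y)-\psi(y+q_N\rho).
$$
As $\|q_N\rho\|\to0$, the functions $S_N$ tend to $0$ in measure.

Let $C_k$ be the closed arc of radius $\Delta_{N+L}$ centered at $H(b)+k\rho$. By~\eqref{EQ:CF}, for $N\geq2$ any $q_N$ consecutive arcs $C_k$ are pairwise disjoint. Let $0\leq j<q_N$. On $C_{-j}$, the measure $dS_N$ is the sum of an atom of mass $a$ at the center and a signed measure of total variation at most
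$$
\sum_{i=0}^{q_N-1}\nu\big(H^{-1}(C_{i-j})\big)\leq\nu(U(N,L)).
$$
Suppose that $\nu(U(N,L))<|a|/2$. Then any two values of $S_N$ taken on opposite halves of $C_{-j}$ differ by more than $|a|/2$. So $|S_N|>|a|/4$ on the whole of one half. These halves have total length $q_N\Delta_{N+L}\geq1/(2A)$, which is impossible for large $N$.
\end{proof}

\noindent\emph{Transversality}. We return to the family. In the next lemma $q_n$, $\Delta_n$ and $I_n$ refer to the map $F_s$.

\begin{lemma}\label{LEM:Transversality}
For every $s\in E$ and $K\geq1$ there is $k_0(s)>q_1$ with the following property. Let $b,x:J\to\R$ be $K$-Lipschitz, $m\in\Z$, $l\geq1$ and $k_0(s)\leq k<q_{n+1}$. Suppose that
$$
|H_s(b(s))+k\rho(s)-H_s(x(s))-m|\leq\Delta_{n+2l}.
$$
Then $F_t^k(b(t))-x(t)-m$ has the sign of $t-s$ for every $t\in J$ with $|t-s|>4e^V\kappa^l/k^2$.
\end{lemma}

\begin{proof}
We treat $\delta:=t-s>0$, the other case being symmetric. Write $F=F_s$ and $P=F+\delta$, so that $F_t\geq P$.

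We first absorb the motion of $b$ and $x$. For all $y$ and $j$ we have the telescoping sums
\begin{align*}
P^j(y)-F^j(y)&=\sum_{i=0}^{j-1}\big(F^i(y_i+\delta)-F^i(y_i)\big), & y_i&=F(P^{j-i-1}(y)),\\
F^{-j}(P^j(y))-y&=\sum_{i=1}^{j}\big(F^{-i}(z_i+\delta)-F^{-i}(z_i)\big), & z_i&=F(P^{i-1}(y)).
\end{align*}
All terms are positive. By Theorem~\ref{THM:Denjoy}, a term is at least $e^{-V}\delta$ when $i$ is the denominator of a convergent. Fix $j$ larger than $Ke^V$ of these denominators and put $k_0(s)=4j$. Then
$$
P^j(y)\geq F^j(y)+K\delta\qquad\text{and}\qquad P^j(y-K\delta)\geq F^j(y).
$$
Since $b(t)\geq b(s)-K\delta$ and $x(t)\leq x(s)+K\delta$, it follows that
\begin{equation}\label{EQ:Frozen}
F_t^k(b(t))-x(t)\geq F^jP^{k-2j}F^j(b(s))-x(s).
\end{equation}

Put $v_0=b(s)$. Let $v_i=P(v_{i-1})$ for $j<i\leq k-j$, and $v_i=F(v_{i-1})$ for the other $i\leq k$. The right-hand side of~\eqref{EQ:Frozen} is then $v_k-x(s)$. The intervals $J_i:=I_n(F^i(v_0))$, $0\leq i\leq k$, project to arcs with disjoint interiors, because $k<q_{n+1}$.

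If some $v_i$ lies to the right of $J_i$, then $v_k$ lies to the right of $J_k$. Otherwise $[v_i-\delta,v_i]\subset J_i$ for $j<i\leq k-j$. In that case~\eqref{EQ:Distortion}, the Cauchy-Schwarz inequality and $\sum|J_i|\leq1$ give
$$
v_k-F^k(v_0)=\sum_{i=j+1}^{k-j}\big|F^{k-i}([v_i-\delta,v_i])\big|\geq e^{-V}\delta\,|J_k|\sum_{i=j+1}^{k-j}\frac1{|J_i|}\geq e^{-V}\delta\,(k-2j)^2|J_k|.
$$
As $k-2j\geq k/2$, in both cases $v_k-F^k(v_0)>\kappa^l|J_k|$. On the other hand, the hypothesis and~\eqref{EQ:Shrinking} give
$$
x(s)+m-F^k(v_0)\leq|I_{n+2l}(F^k(v_0))|\leq\kappa^l|J_k|.
$$
Hence $v_k-x(s)-m>0$, and~\eqref{EQ:Frozen} finishes the proof.
\end{proof}

\noindent\emph{Counting scales}. Let $\mathcal X$ be the set of functions on $J$ formed by $b_1,\ldots,b_d$ and the constants in $[0,1)$. Give mass $1$ to each $b_i$ and put the measure $\fm$ on the constants. We denote this finite measure by $dx$. Its image under $x\mapsto x(s)$ is $\fm_s$. The elements of $\mathcal X$ are uniformly bounded and have a common Lipschitz constant $K\geq1$. Below, $C$ denotes constants which depend only on the family.

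For $s\in E$, let $U_s(N,L)$ be the set~\eqref{EQ:U} for the map $f_s$ and the point $b_1(s)$. Let $U_s'(N,L)$ be defined in the same way, using only $|k|\geq k_0(s)$.

\begin{lemma}\label{LEM:Counting}
For almost every $s\in E$,
$$
\lim_{L\to\infty}\ \liminf_{M\to\infty}\ \frac1M\sum_{N=1}^M\fm_s\big(U'_s(N,L)\big)=0.
$$
Moreover, for almost every $s\in E$ there is $B$ such that $q_n\leq2^{Bn}$ for all $n$.
\end{lemma}

\begin{proof}
If $Z$ is a Borel null set, then $\int_{\rho^{-1}(Z)}\rho'\leq|Z|=0$, since $\rho$ is continuous and monotone. By Proposition~\ref{PROP:Density}, $E\cap\rho^{-1}(Z)$ is null. So the second assertion follows from Khinchin's theorem.

For $x\in\mathcal X$, $k\geq1$ and $m\in\Z$, let $\tau$ be the supremum of the $t\in J$ with $F_t^k(b_1(t))<x(t)+m$, or $\min J$ if there are none. Under the hypotheses of Lemma~\ref{LEM:Transversality} we have $|s-\tau|\leq4e^V\kappa^l/k^2$. These hypotheses also imply $|F_s^k(b_1(s))-x(s)-m|\leq1$, and hence $|m|\leq Ck$.

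Let $T_k(x)$ consist of the points $\tau$ with $|m|\leq Ck$, together with those obtained by exchanging $b_1$ and $x$. This set has $O(k)$ elements and does not depend on $s$. For $j\geq0$ define
$$
D_j(s,x):=\min_{2^j\leq k<2^{j+1}}k^2\dist(s,T_k(x)),\qquad Y_j(s,x):=1+\frac{2\log(4e^V/D_j(s,x))}{\log(1/\kappa)}.
$$
We have $|\{s:D_j(s,x)\leq\varepsilon\}|\leq C\varepsilon$, uniformly in $j$ and $x$. Therefore
$$
\int_J(Y_j(s,x)-L)^+\,ds\leq C\kappa^{L/2}.
$$
By Fatou's lemma, the functions
$$
W_L(s):=\liminf_{p\to\infty}\frac1p\sum_{j<p}\int_{\mathcal X}(Y_j(s,x)-L)^+\,dx
$$
have integral at most $C\kappa^{L/2}$. They decrease with $L$, so they tend to $0$ almost everywhere.

Now fix $s\in E$ with $q_n\leq2^{Bn}$ for all $n$. Suppose that $x(s)\in U'_s(N,L)$, and that this is witnessed by $k$ with $2^j\leq|k|<2^{j+1}$. Define $n$ by $q_n\leq|k|<q_{n+1}$, so that $N>n$. Apply Lemma~\ref{LEM:Transversality} to $|k|$ with $l=\lfloor(N+L-n)/2\rfloor$, exchanging $b_1$ and $x$ if $k<0$. It gives $D_j(s,x)\leq4e^V\kappa^l$, and so
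$$
1\leq N-n\leq Y_j(s,x)-L.
$$
For a given $j$ the index $n$ takes at most three values, by~\eqref{EQ:CF}. Thus each $j$ accounts for at most $3(Y_j(s,x)-L)^+$ values of $N$. If $N\leq M$, then $j<BM$. Integrating over $\mathcal X$ we obtain
$$
\sum_{N=1}^M\fm_s\big(U_s'(N,L)\big)\leq3\sum_{j<BM}\int_{\mathcal X}(Y_j(s,x)-L)^+\,dx.
$$
Take $M=\lfloor p/B\rfloor$ along a sequence of $p$ which realizes $W_L(s)$. This shows that the lower limit in the statement is at most $3BW_L(s)$.
\end{proof}

\noindent\emph{End of the proof}. Suppose that $|E|>0$. Choose $s\in E$ satisfying hypothesis (3) and the conclusions of Proposition~\ref{PROP:Density} and Lemma~\ref{LEM:Counting}. Let $a$ and $\nu$ be as in Lemma~\ref{LEM:Jump}, for the map $f_s$ and the break $b_1(s)$. By hypothesis (2), there is $\eta>0$ such that $\fm_s(X)<\eta$ implies $\nu(X)<|a|/4$.

Choose $L$ so that the lower limit in Lemma~\ref{LEM:Counting} is less than $\eta/4$. Then for arbitrarily large $M$, at least three quarters of the indices $N\leq M$ satisfy $\nu(U_s'(N,L))<|a|/4$. For $M>L$ we also have
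$$
\sum_{N=1}^M\log_2\frac{q_{N+L+1}}{q_N}\leq(L+1)\log_2q_{M+L+1}\leq2(L+1)BM.
$$
So at least three quarters of the indices $N\leq M$ satisfy $q_{N+L+1}\leq Aq_N$, where $A:=2^{8(L+1)B}$. Hence infinitely many $N$ have both properties.

As $N\to\infty$, the sets $U_s(N,L)\setminus U_s'(N,L)$ lie in shrinking neighbourhoods of the finite set $\{f_s^k(b_1(s)):|k|<k_0(s)\}$. By hypothesis (3), this finite set has $\nu$-measure zero. Therefore $\nu(U_s(N,L))<|a|/2$ for infinitely many $N$ with $q_{N+L+1}\leq Aq_N$. This contradicts Lemma~\ref{LEM:Jump}. \qed

\subsection{Proof of Theorem~\ref{THM:Main} and Corollary~\ref{COR:PL}}
Apply Theorem~\ref{THM:Families} to $F_t=F+t$, with $\fm=|d\varphi|$ and with $b_1$ a fixed break. Hypotheses (1) and (2) are clear. For $k\geq1$ the function $t\mapsto F_t^k(x)$ is strictly increasing, and $f$ has countably many breaks. So for all but countably many $t$, no positive iterate of $f_t$ sends a break to a break. This gives (3) and proves Theorem~\ref{THM:Main}.

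Now let $f$ be PL. Take $t$ outside $E(f)$ and outside the countable set above, and write $\rho(t)=p/q$. No periodic orbit of $f_t$ contains a break. If one of them had multiplier $1$, then $F_t^q-p$ would be the identity on a non-trivial maximal interval. Either this interval is $\R$, or it has an endpoint which is a break of $F_t^q$. In both cases a break of $f$ would be periodic. Hence $f_t$ is Morse-Smale.

Replacing $f$ by $f+t$ keeps the breaks and translates their images by $t$. So Corollary~\ref{COR:PL} follows from Fubini's theorem. \qed

\subsection{Proof of Theorem~\ref{THM:Tori}}
Let $\theta_0$ be a direction without closed leaves which is not parallel to a side of the polygons. By Kneser's theorem, a foliation of the torus without closed leaves is a suspension. So there is a transverse polygonal simple closed curve $\Sigma$ which avoids the vertices and meets every half-leaf.

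By compactness, $\Sigma$ keeps these properties for all $\theta$ in a compact interval $J$ around $\theta_0$. We may also assume that the sides are uniformly transverse to these directions, and that a leaf crosses boundedly many polygons between two visits to $\Sigma$. Parametrize $\Sigma$ by $\T$ piecewise affinely, crossing the leaves from right to left. Let $Z$ be the finite set formed by the vertices and the endpoints of the affine pieces of $\Sigma$.

The return map $f_\theta(x)$ is continuous and piecewise smooth in $(\theta,x)$, and PL in $x$. Each branch is a composition of boundedly many gluing maps and projections between segments in the direction $\theta$. Hence its slopes lie in a fixed compact subset of $(0,\infty)$. Its derivative in $\theta$ is a sum of positive terms, one for each straight piece of the leaf, and each term is comparable to the length of that piece. The total length is bounded above and below. So the lifts of $f_\theta$ form a monotone family.

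Every break of $f_\theta$ is a point of $Z\cap\Sigma$, or the first point where the backward leaf from a point of $Z$ hits $\Sigma$. By the same derivative bounds, these points are Lipschitz functions $b_1,\ldots,b_d$ of $\theta$. This gives hypotheses (1) and (2) of Theorem~\ref{THM:Families}, with $\fm=0$.

Let $b_1$ come from a singular vertex. A leaf segment with both endpoints in $Z$ is determined by these endpoints and by the finite sequence of sides and vertices that it meets. So such segments exist in only countably many directions. In any other direction, the jump at $b_1(\theta)$ is, up to sign, the logarithm of the holonomy of that vertex, and its orbit contains no other break. This is hypothesis (3). Therefore almost every $\theta\in J$ has a closed leaf. Countably many such intervals cover all the possible $\theta_0$, so almost every direction has a closed leaf.

Finally, discard the countably many directions in which a closed leaf passes through a vertex. A closed leaf with multiplier $1$ lies in a band of closed leaves, which extends until it meets a vertex. So the remaining directions have no such leaf, and almost all of them are Morse-Smale. \qed

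\end{document}
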